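# Quadratic points are potentially dense on every K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every projective K3 surface in characteristic zero is, after a finite extension of the ground field, rationally dominated by a double cover of the plane. Consequently every K3 surface over a number field acquires a Zariski dense set of quadratic points after a finite extension, whatever its degree and Picard rank. We also show that in Picard rank at least two, rational points are potentially dense on the symmetric square, with one possible exceptional Picard lattice, for which the symmetric cube works.

## 1. Introduction

A variety over a number field $K$ is *potentially dense* if its $L$-points are Zariski dense for some finite extension $L/K$. Every K3 surface $S$ is expected to be potentially dense. Bogomolov and Tschinkel [BT] proved this when $S$ is elliptic or has infinite automorphism group. The typical case, geometric Picard rank $\rho=1$, remains open (see [Go]).

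It is therefore natural to ask for the least $n$ such that points of degree at most $n$ over a fixed number field are dense. To my knowledge, the best previous results are the following.

* Hassett and Tschinkel [HT] proved that some Hilbert scheme $S^{[n]}$ is potentially dense, and asked for the smallest such $n$. For $\rho=1$ and degree $2d$ they obtain $n=d+1$, and $n=2$ for generic $S$ when $d$ is a square.
* Gong [Go] recently proved potential density for hyperkähler varieties of the known deformation types that have a rational Lagrangian fibration. By [BM] this covers $S^{[n]}$ whenever $\operatorname{Pic}(S_{\bar K})\oplus\langle 2-2n\rangle$ is isotropic. For $\rho=1$, this means that $d(n-1)$ is a square.
* One can pull back rational points under a dominant map $S\dashrightarrow\mathbb P^2$. The best known general bound for the least degree $\operatorname{irr}(S)$ of such a map is Stapleton's $O(\sqrt d)$. It is conjectured that $\operatorname{irr}(S)$ is unbounded. See [BDELU, §4] and [CM].

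None of these gives a bound independent of $S$. We show that degree two always suffices. A *double plane* is a geometrically integral surface $w^2=F(s,t)$, with $F$ a polynomial.

**Theorem A.** *Let $S$ be a projective K3 surface over a field $K$ of characteristic zero. Over some finite extension $L/K$ there are a double plane $Z$ and a dominant rational map $Z\dashrightarrow S_L$.*

**Theorem B.** *Let $S$ be any K3 surface over a number field $K$. There is a finite extension $L/K$ such that the points of degree exactly two over $L$ are Zariski dense in $S$. One can choose $L$ so that they are also dense in $S(\mathbb C)$ in the classical topology, for every embedding $L\subset\mathbb C$.*

In particular $S$ has dense rational points over the maximal abelian extension of $L$. Theorem A also gives dense points of degree at most two over a finite extension of any field of characteristic zero, for instance $\mathbb C(t)$.

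Theorem A determines the unirational degree of irrationality, which is the minimum of $\operatorname{irr}(Z)$ over surfaces $Z$ dominating $S$. As K3 surfaces are not unirational,
$$\operatorname{uni.irr}(S)=2\quad\text{for every complex projective K3 surface } S.$$
So the unboundedness conjectured for $\operatorname{irr}$ fails for $\operatorname{uni.irr}$.

Potential density of $S^{[2]}$ is stronger than potential density of points of degree at most two. For this stronger property we obtain a uniform answer to the question of Hassett and Tschinkel in all Picard ranks other than one.

**Theorem C.** *Let $S$ be a K3 surface over a number field $K$, with $\rho\ge2$. If $\operatorname{Pic}(S_{\bar K})\not\cong\langle6\rangle\oplus\langle-2\rangle$, then $S^{[2]}$ is potentially dense. For the remaining lattice, $S^{[3]}$ is potentially dense.*

The isotropic case of Theorem C is Gong's theorem, and our contribution is the anisotropic case. Isotropy alone gives no uniform $n$: for the lattice $\langle 2p\rangle\oplus\langle-2\rangle$ with $p$ prime, it requires $1-n$ to be a square modulo $p$.

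We do not prove potential density of $S$ itself. That conjecture is the only possible improvement of the degree in Theorem B.

**Idea of the proof.** Abelian fibrations on $S^{[2]}$ exist only for special Picard lattices. When there is none, Pell's equation produces a contractible divisor other than the diagonal. This divisor is birationally a conic bundle over a second K3 surface $S'$. Over a rational curve in $S'$ it restricts to a rational surface. The tautological double cover of that surface dominates $S$ once the curve has large degree.

The link between rational curves in $S^{[2]}$ and hyperelliptic curves on $S$ is well known [FKP]. So is the structure of contractible divisors [Wi, BM, vGK].

## 2. The Hilbert square

In §§2–4 the ground field is $\mathbb C$. Let $S$ be a projective K3 surface with symplectic form $\sigma$, and put $X=S^{[2]}$.

By [Be], $X$ is a hyperkähler fourfold with $b_3(X)=0$. Its symplectic form $\omega$ is induced by $\mathrm{pr}_1^*\sigma+\mathrm{pr}_2^*\sigma$. The Beauville–Bogomolov form $q$ gives an orthogonal decomposition
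$$\operatorname{Pic}X=\operatorname{Pic}S\oplus\mathbb Z\delta,\qquad q(\delta)=-2,$$
of signature $(1,\rho)$. A prime divisor pairs positively with ample classes, and two distinct prime divisors pair nonnegatively [Bo, §4]. A prime divisor $D$ is *exceptional* if $q(D)<0$.

We call the following prime divisors *standard*.

* The divisor $\Delta\cong\mathbb P(T_S)$ of nonreduced subschemes. Its class is $2\delta$, and $\omega|_\Delta$ is the pullback of $2\sigma$.
* For an integral curve $C\subset S$, the closure $D_C$ of $\{x+y: x\in C,\ y\ne x\}$. Its class is $[C]$. It is birational to $C\times S$, and $\omega$ restricts to the pullback of $\sigma$ from the second factor.

We call a prime divisor *K3-ruled* if it is birational to a smooth projective threefold $W$ having a morphism onto a projective K3 surface with general fibre $\mathbb P^1$.

We use the following known results.

**(F1)** A complex projective K3 surface contains infinitely many integral rational curves [CGL]. Since it is not uniruled, only finitely many have degree below a given bound.

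**(F2)** If $e\in\operatorname{Pic}X$ and $q(e)=-2$, then some nonzero integer multiple of $e$ is effective ([Ma1, Theorem 1.11], [Ma2, Theorem 9.17]).

**(F3)** Let $D\subset X$ be a prime exceptional divisor. There are a smooth projective hyperkähler $X'$ birational to $X$ and a birational morphism $c:X'\to Y$ onto a normal projective variety whose exceptional locus is the strict transform of $D$ [Dr, Proposition 1.4].

**(F4)** A projective symplectic resolution $c:X'\to Y$ is semismall, and the normalization of each component of $\operatorname{Sing}Y$ is a symplectic variety [Ka, Lemma 2.11 and Theorem 2.3]. If $\dim Y=4$, then at all but finitely many singular points of $Y$, the map $c$ is analytically locally the product of $\mathbb C^2$ with the minimal resolution of a Du Val singularity ([Na, §1], [Wi]).

**(F5)** If $\operatorname{Pic}S=\mathbb ZH$ with $H^2=2m^2$ and $m\ge2$, there is a Lagrangian fibration $\pi:X\to\mathbb P^2$, which is a morphism on $X$ itself ([Sa], [Mar]; also [BM, Theorem 1.5, Proposition 13.1 and Lemma 13.3]). The generic case is in [HT].

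## 3. From ruled divisors to double planes

**Proposition 1.** *If $X$ contains a nonstandard K3-ruled prime divisor $D$, then $S$ is dominated by a double plane.*

*Proof.* Let $p:W\to S'$ be the ruling. Identify a dense open subset $W^\circ\subset W$ with an open subset of $D\setminus\Delta$. Then
$$V=\{(x,y)\in S\times S:\ x\neq y,\ x+y\in W^\circ\}$$
is an étale double cover of $W^\circ$. Define
$$u:V\to S,\quad u(x,y)=x,\qquad\qquad v:V\to S',\quad v(x,y)=p(x+y).$$

*Step 1: the general fibre of $v$ is irreducible.* Suppose not. Then the double cover splits over a general fibre of $p$. That fibre therefore has the form $\{x(t)+y(t)\}$, for maps $x,y:\mathbb P^1\to S$ that are not both constant.

It follows that a dense open subset of $D$ lies in the union of the divisors $D_C$ with $C$ rational. There are only countably many such $C$. Hence $D=D_C$ for one of them, contrary to the hypothesis.

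*Step 2: a correspondence between $S$ and $S'$.* Choose a dense open subset $S'^\circ\subset S'$ over which $p$ is smooth with fibres $\mathbb P^1$ and the fibres of $v$ are nonempty irreducible curves. Replace $W^\circ$ and $V$ by the preimages of $S'^\circ$. Now $v$ is smooth with irreducible fibres, and $V$ is irreducible.

The map $u$ is nonconstant on each fibre of $v$, because it separates $(x,y)$ from $(y,x)$. Hence
$$(u,v):V\to S\times S'$$
is quasi-finite, and the closure $\Sigma$ of its image is a prime divisor.

The map $u$ is also dominant. Indeed, if its image lay in a curve $\Gamma$, then by symmetry the threefold $V$ would lie in $\Gamma\times\Gamma$.

Thus $\Sigma$ dominates $S$, so it contains $\{x\}\times S'$ for only finitely many $x$. For all other $x$, the slice $\Sigma_x\subset S'$ is an effective divisor. Fix an ample class $h$ on $S'$. The number $\kappa=\Sigma_x\cdot h$ does not depend on $x$.

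*Step 3: restriction to a rational curve.* By (F1) there is an integral rational curve $R\subset S'$ that meets $S'^\circ$ and satisfies $R\cdot h>\kappa$. Put
$$T=p^{-1}(R)\cap W^\circ,\qquad Z=v^{-1}(R).$$
Both are integral surfaces, and $Z\to T$ has degree two. The generic fibre of $T\to R$ has genus zero, so $T$ is rational by Tsen's theorem. Hence $Z$ is birational to a double plane.

Suppose that $u(Z)$ is not dense. Then its closure is an irreducible curve $\Gamma$. Since $(u,v)$ is quasi-finite, $(u,v)(Z)$ is dense in $\Gamma\times R$. Therefore $\Gamma\times R\subset\Sigma$, and $R$ is a component of $\Sigma_x$ for general $x\in\Gamma$. This gives $R\cdot h\le\kappa$, a contradiction. ∎

## 4. Existence of nonstandard ruled divisors

### 4.1. Exceptional divisors

The next lemma is known (compare [BM, vGK]). We derive it from (F3) and (F4) to make clear that no genericity is needed.

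**Lemma 2.** *Every prime exceptional divisor $D\subset X$ is K3-ruled.*

*Proof.* Take $c:X'\to Y$ as in (F3), with exceptional divisor $D'$. Since $c$ is crepant, $B=c(D')$ is the singular locus of $Y$. By (F4), $B$ is a surface, and its normalization $B^\nu$ has Du Val singularities and trivial canonical class.

Again by (F4), there is a smooth open subset $B^\circ\subset B$, with finite complement, over which the fibres of $c$ form a locally trivial family of trees of smooth rational curves. The components of these fibres are parametrized by a finite étale cover of $B^\circ$. This cover is connected because $D'$ is irreducible. Let $B'$ be the normalization of $B$ in it.

The finite map $B'\to B^\nu$ is étale in codimension one. So $B'$ also has Du Val singularities and trivial canonical class, and its minimal resolution $S'$ is a K3 or an abelian surface. By construction, $D$ is birational to a fibration over $S'$ with general fibre $\mathbb P^1$.

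It remains to exclude abelian surfaces. Let $\mathcal L$ be the local system on $B^\circ$ with basis the components of the fibres. By the decomposition theorem for semismall maps [dCM], $IC_B(\mathcal L)$ is a direct summand of $Rc_*\mathbb Q[4]$. As $B'$ has quotient singularities, $IC_B(\mathcal L)$ is the direct image of $\mathbb Q_{B'}[2]$. Hence $H^1(S',\mathbb Q)=H^1(B',\mathbb Q)$ is a summand of $H^3(X',\mathbb Q)$.

Birational hyperkähler manifolds are deformation equivalent [Hu], so $H^3(X',\mathbb Q)=0$. Thus $S'$ is a K3 surface. ∎

### 4.2. The nonsquare case

**Proposition 3.** *Suppose $S$ has an ample class $H$ with $H^2=2d$, where $d$ is not a square. Then $X$ contains a nonstandard K3-ruled prime divisor.*

*Proof.* Choose positive integers $a,b$ with $a^2-db^2=1$, and put
$$e=bH-a\delta,\qquad \alpha=aH-db\,\delta .$$
Then
$$q(e)=-2,\qquad q(\alpha)=2d,\qquad q(\alpha,e)=0,\qquad q(\alpha,H)=2ad>0.$$
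The class $H$ is nef on $X$ and has positive square. So $\alpha$ lies in the component of $\{q>0\}$ that contains the ample classes.

By (F2), a nonzero multiple of $e$ is the class of an effective divisor. Since $q(\alpha,e)=0$, some prime component $D$ of this divisor satisfies
$$q(\alpha,D)\le0 .$$
If $q(D)\ge0$, then $D$ would be a nonzero class in the closed positive cone, and we would have $q(\alpha,D)>0$. So $D$ is exceptional, and it is K3-ruled by Lemma 2.

Finally,
$$q(\alpha,\Delta)=4db>0,\qquad q(\alpha,D_C)=a\,H\cdot C>0$$
for every curve $C$. Thus $D$ is not standard. ∎

### 4.3. The square case

In this case $\Delta$ is the only exceptional divisor. We move it by fibrewise multiplication.

**Proposition 4.** *Suppose $\operatorname{Pic}S=\mathbb ZH$ with $H^2=2m^2$ and $m\ge2$. Then $X$ contains a nonstandard K3-ruled prime divisor.*

*Proof.* Let $\pi:X\to\mathbb P^2$ be as in (F5), and let $A$ be a general fibre, an abelian surface.

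The space $\operatorname{Pic}(X)_{\mathbb Q}$ is spanned by an ample class and the isotropic class $\pi^*\mathcal O(1)$. Since $q(\Delta)\ne0$, the effective divisor $\Gamma=\Delta|_A$ is a nonzero rational multiple of an ample class. So it is ample, and hence connected. It is smooth by generic smoothness of $\pi|_\Delta$, and therefore irreducible.

Put $r=\Gamma^2/2$. The group of translations preserving $\Gamma$ lies in the kernel of the polarization defined by $\Gamma$. Its order therefore divides $r^2$.

Choose a dense open subset $U\subset\mathbb P^2$ over which $\pi$ and $\pi|_\Delta$ are smooth and $\pi$ has a finite étale multisection $M$, of degree $N$ say. Then $X_U\to U$ is a torsor under an abelian scheme. Define
$$\varphi:X_U\to X_U,\qquad \varphi(z)=z+r\sum_{z'\in M_{\pi(z)}}(z-z').$$
On each fibre, after a choice of origin, $\varphi$ is multiplication by $k=1+rN$ followed by a translation.

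*Claim 1: $\varphi^*\omega=k\omega$.* Pullback by a rational self-map of $X$ preserves global holomorphic forms, so $\varphi^*\omega$ is a constant multiple of $\omega$. Let $\xi$ be a translation-invariant vector field on $A$, and let $\eta\in T_zX$ with $z\in A$. Because $A$ is Lagrangian and compact, $\omega(\xi_z,\eta)$ depends only on $\xi$ and $d\pi(\eta)$, and not on $z$. This pairing is nonzero. The map $d\varphi$ multiplies $\xi$ by $k$ and preserves $d\pi(\eta)$. This proves the claim.

Let $D$ be the closure of $\varphi(\Delta\cap X_U)$.

*Claim 2: $\varphi:\Delta\dashrightarrow D$ is birational.* Since $k$ is prime to $r$, we have $\Gamma+\tau\ne\Gamma$ for every nonzero $k$-torsion point $\tau$. So each set $\Gamma\cap(\Gamma+\tau)$ is finite, and $\varphi|_\Gamma$ is generically injective. As $\varphi$ commutes with $\pi$, the claim follows.

In particular $D$ is K3-ruled. Suppose that it is standard. Then $D$ is birational to $C\times S$ for a curve $C$, in such a way that $\omega|_D$ is the pullback of $\varepsilon\sigma$ with $\varepsilon\in\{1,2\}$. The curve $C$ is rational, because $\Delta$ has no holomorphic one-forms.

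Since $S$ is not uniruled, the birational map $\Delta\dashrightarrow C\times S$ and its inverse send general rulings to rulings. It therefore descends to a birational self-map $\psi$ of $S$, which is an automorphism. By Claim 1,
$$\varepsilon\,\psi^*\sigma=2k\,\sigma .$$
But $\psi$ preserves $\int_S\sigma\wedge\bar\sigma$, so $\varepsilon=2k\ge4$. This is a contradiction. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** First let $K=\mathbb C$.

Suppose $\rho\ge2$. We claim that some ample class $H$ has $H^2/2$ not a square. Take any ample class $h$; we may assume $h^2=2m^2$. Choose a nonzero class $c$ orthogonal to $h$, so that $c^2=-2j<0$. For large integers $t$, the class $H=th+c$ is ample, and $H^2/2=(mt)^2-j$ lies strictly between two consecutive squares. So Propositions 3 and 1 apply.

Suppose $\operatorname{Pic}S=\mathbb ZH$ with $H^2=2d$. There are three cases.

* If $d$ is not a square, use Propositions 3 and 1.
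* If $d>1$ is a square, use Propositions 4 and 1.
* If $d=1$, then $|H|$ exhibits $S$ itself as a double cover of $\mathbb P^2$.

For general $K$, descend $S$ to a finitely generated subfield $K_0$, and embed $\bar K_0$ in $\mathbb C$. The complex double plane and its map to $S_{\mathbb C}$ are defined over a finitely generated $\bar K_0$-algebra. Geometric integrality and dominance persist over a dense open subset of its spectrum. Specializing at a closed point of this subset gives a double plane dominating $S$ over $\bar K_0$, and hence over a finite extension of $K_0$. Now extend scalars. ∎

**Proof of Theorem B.** Take $L$ and $f:Z\dashrightarrow S_L$ from Theorem A, where $Z$ is given by $w^2=F(s,t)$. Enlarge $L$ to contain $\sqrt{-1}$.

Let $\iota$ be the involution $w\mapsto-w$. We have $f\circ\iota\ne f$, since otherwise $S$ would be unirational. Let $Z^\circ$ be the dense open subset on which $f$ and $f\circ\iota$ are defined and take different values.

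Suppose $z\in Z^\circ$ lies over a point $(s,t)\in L^2$ for which $F(s,t)$ is not a square in $L$. Then $z$ is quadratic, with conjugate $\iota z$. So $f(z)$ has conjugate $f(\iota z)\ne f(z)$, and its degree is exactly two.

By Hilbert's irreducibility theorem, some value $F(s_0,t_0)$ is a nonsquare in $L$. It is then a nonsquare in $L_{\mathfrak p}$ for some finite prime $\mathfrak p$. The same holds for all $(s,t)$ that are $\mathfrak p$-adically close to $(s_0,t_0)$.

By weak approximation, such points of $L^2$ are dense in $\mathbb C^2$ under any embedding $L\subset\mathbb C$. The points of $Z^\circ$ above them are dense in $Z(\mathbb C)$. Since $f$ is dominant, their images are dense in $S(\mathbb C)$, and so also Zariski dense. ∎

## 6. Hilbert squares in Picard rank at least two

We iterate products of elliptic curves under a birational automorphism. Birational automorphisms were used in this way on K3 surfaces in [BT], and on particular Hilbert schemes in [Am1, AL].

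### 6.1. A density criterion

**Lemma 5.** *Let $X$ be a smooth projective variety over $\bar{\mathbb Q}$. Let $f$ be a birational self-map that is an isomorphism in codimension one and has only finitely many periodic prime divisors. Let $\mathcal T\to P$ be a smooth morphism onto a smooth irreducible surface, whose closed fibres are irreducible and potentially dense. If there is an étale morphism $\mu:\mathcal T\to X$, then $X$ is potentially dense.*

*Proof.* Choose a dense affine open subset $X^\circ\subset\mu(\mathcal T)$ that avoids the periodic divisors and on which $f$ is an open immersion.

We use the $p$-adic method of Bell, Ghioca and Tucker, in the form given in [Am2]. Define all the data over a number field $K$, and choose a prime $\mathfrak p$ of good reduction for them. By Hrushovski's twisted Lang–Weil theorem, the reduction of $f$ has a periodic point $\bar x$ whose orbit stays in $X^\circ$ [Am2]. After enlarging $K$, we have $\bar x=\mu(\bar y)$ with $\bar y$ rational over the residue field.

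Let $U\subset X^\circ(K_{\mathfrak p})$ and $U'\subset\mathcal T(K_{\mathfrak p})$ be the residue polydiscs of $\bar x$ and $\bar y$. Some iterate $F$ of $f$ preserves $U$ and is congruent to the identity modulo $p^2$ in coordinates $U\cong\mathcal O_{\mathfrak p}^{\dim X}$. It is an open immersion on a Zariski open set containing $U$.

By [Po], for $x\in U$ and $g$ a regular function on $X^\circ$, the sequence $n\mapsto g(F^nx)$ is given by a power series converging on $\mathbb Z_p$. Strassmann's theorem then gives:

$(*)$ *For $x\in U$, a Zariski closed set that contains $F^nx$ for infinitely many $n\geq 0$ contains it for all $n\ge0$.*

Assume that $X$ is not potentially dense. Fix $\bar{\mathbb Q}\subset\bar K_{\mathfrak p}$ and put $K'=\bar{\mathbb Q}\cap K_{\mathfrak p}$. Take a $K'$-point $y\in U'$ and put $x=\mu(y)$. Let $T_y\subset X$ be the closure of the image of the fibre of $\mathcal T\to P$ through $y$. It has codimension two. We claim that
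$$F(\mu(y))\in T_y. \tag{1}$$

Let $T_n$ be the strict transform of $T_y$ under $F^n$. It contains $F^nx\in U$. There is one number field over which all the $T_n$ have dense rational points. So the closure $Y$ of their union is not $X$.

Suppose $Y$ has a divisorial component. In each such component the $T_n$ that it contains are dense. Hence $F$ maps the finite set of these components to itself, and it does so injectively. They are therefore periodic. But each contains a point $F^nx\in X^\circ$, which is impossible.

So $Y$ has codimension two, and there are only finitely many distinct $T_n$. As $F$ is an open immersion near $U$, we get $T_r=T_y$ for some $r\ge1$. Then $F^{rj}x\in T_y$ for all $j\geq 0$, and $(*)$ gives (1).

Now fix a $K'$-point $y_0\in U'$. Choose an irreducible curve $C\subset P$ over $K'$ that passes through the image of $y_0$ and is smooth there. Its preimage $\mathcal T_C$ is irreducible and smooth at $y_0$. By Hensel's lemma, the $K'$-points of $\mathcal T_C$ lying in $U'$ are Zariski dense in $\mathcal T_C$.

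By (1), $F$ preserves the prime divisor $\overline{\mu(\mathcal T_C)}$. This divisor meets $X^\circ$, a contradiction. ∎

### 6.2. A lattice lemma

For an even lattice $N$, let $W(N)$ be the group generated by reflections in vectors of square $-2$.

**Lemma 6.** *Let $M$ be an even lattice of signature $(1,\rho-1)$ with $\rho\ge2$. Suppose that $N=M\oplus\langle-2\rangle$ is anisotropic and that $W(N)$ has finite index in $O(N)$. Then $M\cong\langle6\rangle\oplus\langle-2\rangle$.*

*Proof.* By Meyer's theorem, $N$ has rank $3$ or $4$. So it is the Picard lattice of a K3 surface [Mo, Corollary 2.9]. By our hypotheses and the Torelli theorem, this surface has finite automorphism group and no elliptic fibration.

By the classification of Nikulin and Vinberg, $N$ is one of eight lattices, denoted $S_1,\dots,S_6,L(24),L(27)$. Their $(-2)$-curves are described in [Ro, Theorem 1 and §3].

The generator of the summand $\langle-2\rangle$ is $W(N)$-conjugate to the class of a $(-2)$-curve. So some $(-2)$-curve has even intersection with every class. This rules out seven of the lattices.

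* For $S_2$, $S_3$ and $S_6$, every row of the intersection matrix of the $(-2)$-curves in [Ro, §3] contains the entry $1$.
* For $S_4$, $S_5$, $L(24)$ and $L(27)$, the surface is a double cover of $\mathbb P^2$ whose branch sextic has a tritangent line. Every $(-2)$-curve lies over a tritangent line or a six-tangent conic. The two curves $B,B'$ over a tritangent line satisfy $B\cdot B'=3$. A curve $A$ over a conic satisfies $A\cdot B+A\cdot B'=2$. Neither term equals $2$, since otherwise $A+B$ or $A+B'$ would be isotropic. Hence $A\cdot B=1$.

Thus $N=S_1=\langle6\rangle\oplus\langle-2\rangle^{2}$. Here all pairings are even, and each of the six $(-2)$-curves is orthogonal to another [Ro, §3.1]. So $M$ contains a vector of square $-2$, and this vector splits off. Comparing determinants gives the result. ∎

### 6.3. Proof of Theorem C

If $\operatorname{Pic}(S^{[n]}_{\bar K})$ is isotropic, then $S^{[n]}_{\mathbb C}$ has a birational hyperkähler model with a Lagrangian fibration [BM, Theorem 1.5]. In that case $S^{[n]}$ is potentially dense by the main theorem of [Go].

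This settles the exceptional lattice, since $\langle6\rangle\oplus\langle-2\rangle\oplus\langle-4\rangle$ contains the isotropic vector $(1,1,1)$. It also lets us assume that $N=\operatorname{Pic}X$ is anisotropic, where $X=S^{[2]}_{\bar K}$. By Lemma 6, $W(N)$ has infinite index in $O(N)$.

By [Ma2, Theorem 6.18 and Lemma 6.23], the product of the group generated by reflections in prime exceptional divisors with the image of $\operatorname{Bir}(X_{\mathbb C})$ is a subgroup of finite index in $O(N)$. For a Hilbert square, these reflections belong to $W(N)$ [Ma1, Theorem 1.2]. So the image of $\operatorname{Bir}(X_{\mathbb C})$ is infinite.

As $O(N)$ is virtually torsion-free, some birational map $f$ acts on $N$ with infinite order. The group $\operatorname{Bir}(X_{\mathbb C})$ is countable, so $f$ is defined over $\bar{\mathbb Q}$. It is an isomorphism in codimension one because $K_X$ is trivial.

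A parabolic isometry of a hyperbolic lattice fixes a nonzero isotropic lattice vector. So $f^*$ is loxodromic: it has real eigenvectors $\alpha_\pm$, with eigenvalues $\lambda^{\pm1}$ and $\lambda>1$, that span a hyperbolic plane.

The class of a periodic prime divisor is orthogonal to $\alpha_\pm$, so it lies in a fixed negative definite subspace. We claim that the classes of distinct periodic prime divisors are linearly independent. Write a relation as
$$\beta=\sum a_iD_i=\sum b_jD'_j,$$
with nonnegative coefficients and no common component. Pairing the two sides gives $q(\beta)\ge0$, so $\beta=0$. Pairing with an ample class then shows that all coefficients vanish. Hence $f$ has only finitely many periodic prime divisors.

By the theorem of Bogomolov and Mumford [HT, Theorem 4.1], there is a smooth family of genus one curves $\mathcal E\to B$ over a smooth curve, with a dominant map $\mathcal E\to S$ over $\bar{\mathbb Q}$. Let $\mathcal T$ be a dense open subset of $\mathcal E\times\mathcal E$ on which the induced map to $X$ is defined and étale. Let $P$ be its image in $B\times B$.

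The closed fibres of $\mathcal T\to P$ are dense open subsets of products of two elliptic curves, so they are potentially dense. Lemma 5 shows that $X$ is potentially dense. ∎
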